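# Reciprocity for the local zeta functions of all linear algebraic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Berman proved uniformity and functional equations for the local zeta functions of an algebraic group under a splitting hypothesis, a lifting condition and a numerical condition on the representation. We prove a reciprocity law that holds for every linear algebraic group over a number field. It removes the first two hypotheses from his functional equation and weakens the third. It also determines the degree of almost every local factor, and gives a necessary and sufficient condition for a functional equation in the reductive case. For nilpotent groups it yields pro-isomorphic functional equations in all naturally graded cases, and it settles a conjecture of Berman, Klopsch and Onn. Finally, we show that uniformity fails in general, even for a nilpotent group of class two.

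## 1. Introduction

### 1.1 Setting

Let $k$ be a number field and $G\le \mathrm{GL}_n$ a closed $k$-subgroup. For a prime $\mathfrak p$ of $k$ and $f\ge1$, let $K=K_f$ be the unramified extension of $k_{\mathfrak p}$ of degree $f$. Write $\mathfrak o,\pi,v$ for its ring of integers, a uniformiser and its valuation, and $q=q_{\mathfrak p}^f$ for its residue cardinality. *For almost all $K$* means for all $\mathfrak p$ outside a finite set and all $f$.

Put $G^+=G(K)\cap \mathrm M_n(\mathfrak o)$ and $G(\mathfrak o)=G(K)\cap\mathrm{GL}_n(\mathfrak o)$. Let $\mu$ be the right Haar measure with $\mu(G(\mathfrak o))=1$. With $t=q^{-s}$, the local zeta function is
$$Z_K(t)=\int_{G^+}|\det g|^s\,d\mu(g)=\sum_{G(\mathfrak o)g\subseteq G^+}t^{v(\det g)}.$$
The family is *finitely uniform* if there are finitely many $W_i\in\mathbb Q(X,Y)$ such that almost every $Z_{k_{\mathfrak p}}(t)$ equals some $W_i(q,t)$. It is *almost uniform* if one $W_i$ suffices.

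As in [DM, Vo], we invert $q$ by inverting Frobenius eigenvalues. An *exponential sum* is a function $f\mapsto\sum_jc_j(t)\alpha_j^f$ on $\mathbb Z$, with finitely many $c_j\in\mathbb C[t]$ and $\alpha_j\in\mathbb C^\times$. It is determined by its values at $f\geq1$. Fix $\mathfrak p$. Suppose that $Z_{K_f}(t)$ is a quotient of exponential sums whose denominator is nonzero for every $f\ne0$. It then extends uniquely to such a quotient $Z(f,t)$ for all $f\neq0$, and we put
$$Z_K^*(t)=Z_K|_{q\to q^{-1}}:=Z(-f,t^{-1}).$$
In the almost uniform case this is $W(q^{-1},t^{-1})$; see the end of §3. A *functional equation* is an identity $Z_K^*=\pm q^at^bZ_K$ with $a,b\in\mathbb Z$.

### 1.2 Previous results

Building on Igusa [Ig] and du Sautoy–Lubotzky [dSL], Berman [Be, Theorem 1.1] proved the following. Suppose that a Levi subgroup $H$ of $G^\circ$ is $k$-split and that the lifting condition of [dSL] holds. Then the $Z_{k_\mathfrak p}$ are almost uniform. Suppose also that the number $r$ of irreducible $H$-summands of $k^n$ equals the dimension $d$ of the central torus. Then a functional equation holds with factor $(-1)^{\operatorname{rank}H}q^{|\Phi^+|+c}t^n$, where $\Phi^+$ is the set of positive roots and $c\ge0$. He left uniformity in general open.

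Recently du Sautoy [dS2] treated non-split connected *reductive* groups. He proved finite uniformity, and a functional equation under a sufficient "central translation condition". To my knowledge, no general functional equation was known without the lifting condition.

The main application is to the pro-isomorphic zeta function $\zeta^\wedge_\Gamma$ of a finitely generated torsion-free nilpotent group $\Gamma$. If $\mathcal L$ is the rational Lie algebra of $\Gamma$ and $G=\operatorname{Aut}\mathcal L$, then $\zeta^\wedge_{\Gamma,p}(s)=Z_{\mathbb Q_p}(p^{-s})$ for almost all $p$ [GSS, §§3–4].

Berman and Klopsch [BK] found a group of Hirsch length 25 without functional equations. Berman, Klopsch and Onn computed a class-two example that violates the lifting condition but has functional equations. They conjectured that, for a graded Lie lattice, the degree of almost every local factor is (up to sign) the minimal weight of a grading [BKO, Conjecture 1.8]. Whether $\zeta^\wedge_\Gamma$ is always finitely uniform is recorded as open in [BGS, §1.1].

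### 1.3 New results

Call a cocharacter $\lambda$ of $G$ *nonnegative* if its $n$ weights are all $\ge0$. Call it *interior* if, in addition, its number of positive weights is the largest possible over an algebraic closure. Let $|\lambda|$ be the sum of its weights.

Fix a Levi $k$-subgroup $H$ of $G^\circ$. By Lemma 1 below, there is an interior $k$-cocharacter $\lambda_*$ that is central in $H$. Define
$$e=\lim_{z\to0}\lambda_*(z),\qquad S=\{g\in G: ge=e\}^\circ,$$
$$G^{++}=\{g\in G^+:g(1-e)\equiv0 \bmod \pi\},\qquad Z_K^\circ(t)=\int_{G^{++}}|\det g|^s\,d\mu(g).$$
Let $u$ be the dimension of a maximal unipotent subgroup of $S_{\bar k}$, and $r_K$ the dimension of a maximal $K$-split torus of $S$. In the main case, where some cocharacter has only positive weights, we have $e=0$, $S=G^\circ$ and $G^{++}=G(K)\cap\pi \mathrm M_n(\mathfrak o)$.

**Theorem A (reciprocity).** *For every $G$ and almost all $K$, the function $Z_K^*$ is defined and*
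$$Z_K^*(t)=(-1)^{r_K}q^{u}\,Z_K^\circ(t).$$

Let $P_K$ and $P_K^\circ$ be the sets of nonnegative and interior cocharacters of a maximal $K$-split torus of $G$. Put $b_K=\min\{|\lambda|:\lambda\in P_K^\circ\}$. Call $P_K$ *Gorenstein* if $P_K^\circ=\lambda_0+P_K$ for some $\lambda_0$.

**Theorem B.** *For every $G$ and almost all $K$:*

1. *The rational function $Z_K(t)$ has degree $-b_K$.*
2. *If $G$ contains the scalar matrices, then $Z_K^*=(-1)^{r_K}q^ut^nZ_K$.*
3. *If $Z_K$ satisfies a functional equation, then $P_K$ is Gorenstein.*
4. *If $G^\circ$ is reductive and $P_K$ is Gorenstein, then $Z_K^*=(-1)^{r_K}q^ut^{b_K}Z_K$.*

Part 2 contains Berman's functional equation. Indeed, the central torus of his split group $H$ acts by scalars on the $r$ summands, so it embeds in $\mathbb G_m^r$. If $d=r$, it is all of $\mathbb G_m^r$ and contains the scalars. Part 2 also identifies his constant $c$ as the dimension of the unipotent radical. Over number fields, parts 3 and 4 replace du Sautoy's sufficient condition by an equivalence.

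By a *grading* of a Lie algebra we mean one by positive integers. Its weight is $\sum_i i\dim\mathcal L_i$, and $\operatorname{wt}$ denotes the least weight of a grading. A grading is *natural* if $\mathcal L_1$ generates the algebra. Every nilpotent Lie algebra of class two has a natural grading.

**Theorem C.** *Let $\Gamma$, $\mathcal L$ and $G=\operatorname{Aut}\mathcal L$ be as above, and suppose that $\mathcal L$ has a grading.*

1. *Suppose the grading is natural, of weight $b$. Let $\delta=\sum_i i\dim\operatorname{Der}_i(\mathcal L)$, where $\operatorname{Der}_i$ denotes the derivations of degree $i$. Then for almost all $p$,*
$$\zeta^\wedge_{\Gamma,p}(s)|_{p\to p^{-1}}=(-1)^{r_{\mathbb Q_p}}\,p^{u+\delta-bs}\,\zeta^\wedge_{\Gamma,p}(s).$$
2. *For almost all $p$, the degree of $\zeta^\wedge_{\Gamma,p}$ in $p^{-s}$ is $-\operatorname{wt}(\mathcal L\otimes\mathbb Q_p)$.*
3. *Suppose that almost all local factors satisfy functional equations. This may be meant either as in §1.1, or in the sense that they are given by finitely many $W_i$, each satisfying an identity $W_i(X^{-1},Y^{-1})=\pm X^aY^bW_i(X,Y)$. Then $b=\operatorname{wt}(\mathcal L)$ for almost all $p$.*
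4. *There is such a $\Gamma$ of Hirsch length $9$ for which the degree is $-19$ for almost all $p\equiv1 \pmod 4$, and $-32$ for almost all $p\equiv3\pmod 4$.*

So the conjecture of [BKO] is false as stated, and it becomes true when gradings are taken over $\mathbb Q_p$. Its prediction for symmetry factors holds with gradings over $\mathbb Q$.

**Theorem D (non-uniformity).**

1. *For every projective $k$-variety $X$ there is a group $G\cong\mathbb G_m\times\mathbb G_a^m$ in some $\mathrm{GL}_n$ such that, for almost all $K$, the coefficient of $t^n$ in $Z_K$ is $1+(q-1)|X(\mathbb F_q)|$.*
2. *Let $E$ be the elliptic curve $y^2=x^3-x$. There is a group $\Gamma$ of class $2$ and Hirsch length $17$ which, for almost all $p$, has exactly*
$$p^{96}\Big(p^6+p^5+2p^4+3p^3+2p^2+p-1+(p-1)(p^2-1)\,|E(\mathbb F_p)|\Big)$$
*pro-isomorphic subgroups of index $p^{20}$. Its pro-isomorphic zeta function is not finitely uniform.*

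Thus the lifting condition can be dropped from Berman's functional equation, but not from his uniformity statement.

**Sources of the method.** We use Denef's formula [De] in the symmetric form of Denef–Meuser [DM]; see also Bittner [Bi]. Their homogeneity hypothesis is replaced by the duality between a variety with a contracting $\mathbb G_m$-action and its projective core, familiar from [HR]. Reduction modulo $q-1$ is in the spirit of Evseev [Ev]. The example in C(4) twists the cone used in [Be, BK], and the example in D(2) uses du Sautoy's matrix from [dS1].

## 2. Tools

Objects defined over a finitely generated field of characteristic zero extend over a finitely generated subring, keeping properties such as smoothness, properness, normal crossings and geometric connectedness. We use this without comment. For a $k$-variety $X$, let $\#X=\#X(f)$ be the number of $\mathbb F_q$-points of its reduction. Basic facts on algebraic groups are in [Bo]. We also use the following standard results.

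**(T1) Weil conjectures.** Let $X$ be smooth and projective of pure dimension $d$. Then $\#X(f)$ is an exponential sum whose $\alpha_j$ are algebraic and are $\ell$-adic units for all $\ell\nmid q$. Moreover $\#X(-f)=q^{-d}\#X(f)$.

**(T2) Lang and Hensel.** If $Q\le G$ is connected, then $G(\mathfrak o)\to(G/Q)(\mathfrak o)$ is onto at primes of good reduction. Indeed, each fibre is a torsor under a smooth group with connected special fibre.

**(T3) Resolution** [Ko, Chapter 3]. Let $X_0$ be a smooth dense open subset of a variety $X$ in characteristic zero. There is a projective birational morphism $Y\to X$, an isomorphism over $X_0$, with $Y$ smooth and $Y\setminus X_0$ a simple normal crossings divisor. It can be chosen equivariant for an algebraic group action preserving $X_0$. It can also be chosen to make invertible a given ideal that is trivial on $X_0$.

**(T4) Cells** [De]. Let $Y$ be smooth of relative dimension $d$ over $\mathfrak o$, with a relative simple normal crossings divisor $\bigcup E_i$. Let $\omega$ be a rational $d$-form with divisor $\sum(\nu_i-1)E_i$. Consider the points of $Y(\mathfrak o)$ with a given reduction, which lies on $E_i$ exactly for $i\in I$. They form a disc $(\pi\mathfrak o)^d$ whose coordinates include local equations $y_i$ of these $E_i$. For integers $n_i\geq 1$, the *cell* $\{v(y_i)=n_i,\ i\in I\}$ has $|\omega|$-measure
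$$q^{-d}\prod_{i\in I}(q-1)q^{-\nu_in_i}.\tag{1}$$

**(T5) Białynicki-Birula decomposition** [BB, He]. Let $\mathbb G_m$ act on a smooth quasi-projective $k$-variety. Each connected component $F$ of the fixed locus is smooth. The points whose limit as $z\to0$ lies in $F$ form a locally closed subvariety, which is a Zariski-locally trivial affine space bundle over $F$. Its rank $d_F^+$ is the number of positive tangent weights along $F$. The same holds for $z\to\infty$, with the number $d_F^-$ of negative weights.

**Lemma 1.** *All interior cocharacters of a maximal torus are positive on the same set $J$ of weights, and every nonnegative cocharacter vanishes on the other weights. There is an interior $k$-cocharacter $\lambda_*$ central in $H$.*

*Proof.* A sum of nonnegative cocharacters is positive on the union of their sets of positive weights. This gives the first claim. For the second, take a maximal $k$-torus of $H$. Sum an interior cocharacter over its orbit under the Weyl group and the Galois group. The result is interior and invariant, hence central in $H$ and defined over $k$. ∎

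Every maximal torus of $H$ contains the image of $\lambda_*$. So, for each such torus, $1-e$ is the projection onto the weight spaces belonging to $J$.

**Lemma 2.** *For almost all $K$, $\#S(f)$ is an exponential sum whose $\alpha_j$ are $\ell$-adic units for $\ell\nmid q$, and*
$$\#S(-f)=(-1)^{r_K}q^{-u-\dim S}\,\#S(f).$$

*Proof.* By Lang's theorem, the reduction of $S$ modulo $\mathfrak p$ has a Borel subgroup $B_0$ with maximal torus $T_0$, and $\#S=q^u\cdot\#T_0\cdot\#(S/B_0)$. Here $\#T_0=\prod(q-\varepsilon)$, where $\varepsilon$ runs over the eigenvalues of the $f$-th power of Frobenius on the character lattice.

These eigenvalues are roots of unity, and their multiset is stable under inversion. The eigenvalue $1$ has multiplicity $r_K$, since Borel pairs lift to $\mathfrak o$. Hence
$$\#T_0(-f)=\prod(q^{-1}-\varepsilon^{-1})=(-1)^{r_K}q^{-\dim T_0}\#T_0(f).$$
Now apply (T1) to $S/B_0$, which has dimension $\dim S-\dim T_0-u$. ∎

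## 3. Proof of Theorem A

**Step 1: the orbit $Ge$ is closed in $\mathrm M_n$.** Work over $\bar k$. Take a Borel subgroup $B=UT$ with $T\le H$, and a basis making $T$ diagonal and $U$ unitriangular. As $G/B$ is complete, it suffices to show that $Be$ is closed.

A point $x$ of its closure is the value at $z=0$ of an integral matrix $be$, with $b\in B(\bar k((z)))$. Write $b=\tau w\lambda(z)$, where $\tau\in T(\bar k[[z]])$, $w\in U(\bar k((z)))$ and $\lambda$ is a cocharacter. The diagonal of $w\lambda(z)e$ shows that $\langle\chi,\lambda\rangle\ge0$ for all weights $\chi\notin J$. So $\lambda+m\lambda_*$ is nonnegative for large $m$. By Lemma 1, $\langle\chi,\lambda\rangle=0$ for $\chi\notin J$, that is, $\lambda(z)e=e$.

Thus $x\in\tau(0)\overline{Ue}$. Orbits of unipotent groups on affine varieties are closed, so $x\in Be$.

**Step 2: reduction to $S$.** By Step 1, the map $G/S\to\mathrm M_n$, $gS\mapsto ge$, is finite. For almost all $K$ and $g\in G^+$, the matrix $ge$ is integral, so $gS\in(G/S)(\mathfrak o)$. By (T2), $g\in G(\mathfrak o)S^+$.

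Hence $S(\mathfrak o)\backslash S^+\to G(\mathfrak o)\backslash G^+$ is a bijection. It preserves $v(\det g)$ and the condition $g(1-e)\equiv0$. For $g\in S^+$ this condition says $g\equiv e \bmod \pi$. We may therefore compute both $Z_K$ and $Z_K^\circ$ on $S$.

**Step 3: an explicit formula.** Let $M$ be the closure of $S$ in $\mathrm M_n$, and put $d=\dim S$. Then $S=\{x\in M:\det x\ne0\}$, and $xe=e$ for all $x\in M$. Let $\mathbb G_m$ act on $M$ by $x\mapsto x\lambda_*(z)$.

Choose an equivariant resolution $\beta:Y\to M$ as in (T3), with $Y\setminus S=\bigcup E_i$. Put $E_I=\bigcap_{i\in I}E_i$, with $E_\emptyset=Y$. Let $E_I'=E_I\setminus\bigcup_{j\notin I}E_j$ and $Y_0=\beta^{-1}(e)$.

Write $\sum N_iE_i$ for the divisor of $\det\circ\beta$, so that $N_i\ge1$. Write $\sum(\nu_i-1)E_i$ for the divisor of a right-invariant $d$-form $\omega$ on $S$. Put $x_i=q^{-\nu_i}t^{N_i}$.

Since $\beta$ is proper, $S^+=\{y\in Y(\mathfrak o):\det\beta(y)\neq0\}$. The $|\omega|$-measure of $S(\mathfrak o)$ is $q^{-d}\#S$. Summing (1) over all cells gives
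$$\#S\cdot Z_K=\sum_I\#E_I'\prod_{i\in I}\frac{(q-1)x_i}{1-x_i}.$$
The same formula with $E_I'\cap Y_0$ in place of $E_I'$ computes $\#S\cdot Z_K^\circ$. Write each factor as $1+\frac{qx_i-1}{1-x_i}$ and expand. With $\varphi_I=\prod_{i\in I}\frac{qx_i-1}{1-x_i}$, we obtain
$$\#S\cdot Z_K=\sum_I\#E_I\,\varphi_I,\qquad \#S\cdot Z_K^\circ=\sum_I\#(E_I\cap Y_0)\,\varphi_I.\tag{2}$$

**Step 4: contraction.** For $x\in M$ we have $x\lambda_*(z)=e+x(1-e)\lambda_*(z)$. This always tends to $e$ as $z\to0$. It has a limit as $z\to\infty$ only if $x=e$. Since $\beta$ is proper:

- every point of $Y$ has a limit as $z\to0$;
- a point has a limit as $z\to\infty$ exactly when it lies in $Y_0$;
- the fixed locus lies in $Y_0$, so it is projective.

Each nonempty $E_I$ is smooth, $\mathbb G_m$-stable and of pure dimension $d-|I|$. Let $F$ run over the components of its fixed locus. By (T5),
$$\#E_I=\sum_Fq^{d_F^+}\#F,\qquad\#(E_I\cap Y_0)=\sum_Fq^{d_F^-}\#F.\tag{3}$$
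Each $F$ is smooth and projective, and $\dim F+d_F^++d_F^-=d-|I|$. So (T1) gives
$$\#E_I(-f)=q^{|I|-d}\,\#(E_I\cap Y_0)(f).$$

**Step 5: inversion.** By (2), (3) and Lemma 2, $Z_K^*$ is defined. The substitution $(f,t)\mapsto(-f,t^{-1})$ inverts $q$ and each $x_i$, so it multiplies $\varphi_I$ by $q^{-|I|}$. Therefore
$$\#S(-f)\,Z(-f,t^{-1})=q^{-d}\,\#S(f)\,Z_{K_f}^\circ(t).\tag{4}$$
Lemma 2 now gives Theorem A. ∎

**Comparison with the uniform notion.** Suppose $Z_{k_\mathfrak p}=W(q,t)$ for almost all $\mathfrak p$. After clearing denominators, (2) becomes a linear relation between point counts of fixed varieties, with coefficients polynomial in $q$ and $t$. By [Ro, Theorem 3.2], such a relation holds for almost all $K$ once it holds for $f=1$ and almost all $\mathfrak p$. Hence $Z_K^*=W(q^{-1},t^{-1})$, as in [Be].

The same conclusion holds whenever $Z_{K_f}=W(q,t)$ for all $f$ in residue classes $\pm f_0$ modulo some integer. This is because an exponential sum is determined on a residue class by its values at the positive members. This covers the local types of [dS2].

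## 4. A congruence modulo $q-1$

Put $h_K(t)=\sum_{\lambda\in P_K}t^{|\lambda|}$ and $h_K^\circ(t)=\sum_{\lambda\in P_K^\circ}t^{|\lambda|}$.

**Proposition 3.** *After excluding finitely many $\mathfrak p$, the following hold.*

1. *Only finitely many pairs $(h_K,h_K^\circ)$ occur. For fixed $\mathfrak p$, the pair depends only on $\gcd(f,n!)$.*
2. *$Z_K\equiv h_K$ and $Z_K^\circ\equiv h_K^\circ$ coefficientwise modulo $q-1$.*
3. *The lowest term of $Z_K^\circ$ has degree $b_K$.*

*Proof.* We first choose Borel subgroups uniformly in $\mathfrak p$. Let $k'$ be the function field of the geometrically integral $k$-variety of Borel subgroups of $H$. Over $k'$, the group $G^\circ$ has a Borel subgroup $B=U\rtimes T$ with $T\le H$.

These groups, and the compactification constructed below, extend over a smooth finitely generated $\mathcal O_k$-algebra $R$ with fraction field $k'$. Almost all fibres of $\operatorname{Spec}R$ are geometrically integral. By the Lang–Weil estimate and Hensel's lemma, there is an $\mathcal O_k$-homomorphism $R\to\mathcal O_{k_\mathfrak p}$ for almost all $\mathfrak p$. We specialise along one such homomorphism.

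The torus $T$ now splits over an unramified extension. Frobenius $\sigma$ permutes its weights on $n$-space. These weights generate the character lattice, so $\sigma^{n!}=1$. Since $T$ lies in a Borel subgroup over $K$, it contains a maximal $K$-split torus of $G$, and all such tori are conjugate. We may thus take $P_K$ and $P_K^\circ$ inside $X_*(T)^{\sigma^f}$. The character lattice with its weights is independent of $\mathfrak p$ up to isomorphism. This proves part 1.

As $G/B$ is projective, (T2) gives $G(K)=G(\mathfrak o)B(K)$. So the cosets $G(\mathfrak o)g$ are represented, without repetition, by
$$g=w\lambda(\pi),\qquad w\in U(\mathfrak o)\backslash U(K),\quad\lambda\in X_*(T)^{\sigma^f}.$$
Let $e_\chi$ be the projection onto the $\chi$-weight space. It is integral over an unramified extension. Put $m_\chi(w)=-v(we_\chi)$, where the valuation of a matrix is the least valuation of an entry.

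Since $\operatorname{tr}(we_\chi)=\operatorname{rank}e_\chi$ is a unit, $m_\chi(w)\ge0$. All $m_\chi(w)$ vanish exactly when $w\in U(\mathfrak o)$. Moreover,
$$w\lambda(\pi)\in G^+\iff\langle\chi,\lambda\rangle\ge m_\chi(w)\ \text{ for all }\chi.$$
Membership of $G^{++}$ requires in addition strict inequality for $\chi\in J$.

Thus $\lambda$ contributes to $Z_K$, respectively $Z_K^\circ$, only if it lies in $P_K$, respectively $P_K^\circ$. In that case the coset $w=1$ contributes $t^{|\lambda|}$. This proves part 3. For part 2 it remains to prove the following.

*Claim. For each nonzero integer vector $(a_\chi)$, the number of $U(\mathfrak o)$-cosets in the compact set $\Omega=\{w\in U(K):m_\chi(w)=a_\chi\ \forall\chi\}$ is divisible by $q-1$.*

Take the projective closure of $U\subseteq\mathrm M_n$. Over a splitting field of $T_{k'}$, the entries of $we_\chi$ generate a fractional ideal $\mathfrak a_\chi$ on it. By the trace identity, $\mathfrak a_\chi$ is trivial on $U$. The product $\prod_\chi\mathfrak a_\chi$ is Galois invariant, so it is defined over $k'$. It becomes an ordinary ideal after twisting by a multiple of the hyperplane at infinity.

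By (T3), $U$ has a smooth projective compactification over $k'$, with simple normal crossings boundary, on which this product is invertible. Then each factor $\mathfrak a_\chi$ is invertible too. So it is locally generated by a Laurent monomial in equations of the boundary. After specialisation, each $m_\chi$ is therefore constant on every cell of (T4).

Hence $\Omega$ is a disjoint union of cells, finitely many by compactness. They all have $I\neq\emptyset$, because $\Omega\cap U(\mathfrak o)=\emptyset$. An invariant top form on $U$ gives each $U(\mathfrak o)$-coset measure $q^{-\dim U}\#U=1$. By (1), the number of cosets lies in $(q-1)\mathbb Z[1/q]$. It is an integer, so the claim follows. ∎

## 5. Proof of Theorem B

**Part 1.** Write $Z_{K_f}^\circ=\sum_ma_m(f)t^m$. By (2) and (3), $\#S\cdot a_m$ is an integer polynomial in $q^{\pm1}$ and the numbers $\#F$. This defines $a_m(f)\in\mathbb Q$ for all $f\ne0$.

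After clearing denominators, (4) is an identity of exponential sums, so it also holds with $-f$ in place of $f$. Hence $Z_K(t^{-1})$ is a nonzero constant times $\sum_ma_m(-f)t^m$. We must show that this series has order $b_K$.

Put $f_j=f\,(j!-1)$. For every prime $\ell\nmid q$ and every algebraic $\ell$-adic unit $\alpha$, we have $\alpha^{f_j}\to\alpha^{-f}$ as $j\to\infty$. So $a_m(f_j)\to a_m(-f)$ in $\mathbb Q_\ell$. For large $j$, Proposition 3(1) gives $h^\circ_{K_{f_j}}=h_K^\circ$. Also $q-1$ divides $q_\mathfrak p^{f_j}-1$.

If $m<b_K$, then $a_m(f_j)=0$ for large $j$, so $a_m(-f)=0$.

Let $m=b_K$, and let $c>0$ be the coefficient of $t^m$ in $h_K^\circ$. Then $a_m(f_j)\equiv c \pmod{q-1}$ for large $j$. If $a_m(-f)$ were zero, taking limits at the primes $\ell\mid q-1$ would give $q-1\mid c$. As $c$ takes only finitely many values, this is impossible for large $q$.

**Part 2.** Here $e=0$ and $G^{++}=G^+\pi$. So $Z_K^\circ=t^nZ_K$, and Theorem A applies.

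**Part 3.** By Theorem A, a functional equation gives $Z_K^\circ=\pm q^{a-u}t^bZ_K$. Comparing lowest terms, the sign is $+$, $a\geq u$ and $b=b_K$. Proposition 3(2) then gives $h_K^\circ\equiv t^{b_K}h_K \pmod{q-1}$.

Only finitely many series $h_K^\circ-t^{b_K}h_K$ occur, so for large $q$ this congruence is an equality. Choose $\lambda_0\in P_K^\circ$ with $|\lambda_0|=b_K$. Then $\lambda_0+P_K\subseteq P_K^\circ$, and the two sets have the same generating series. So they are equal.

**Part 4.** By Step 2 of §3 we may assume that $G$ is connected. Then $G=H$ commutes with $e$. Let $P_K^\circ=\lambda_0+P_K$. The element $\lambda_0$ uniquely minimises $|\lambda|$ on $P_K^\circ$, so the relative Weyl group fixes it. Hence all relative roots vanish on it, and it is central.

By the Cartan decomposition [Ti, §3.3], every $g\in G(K)$ lies in some $G(\mathfrak o)\lambda(\pi)G(\mathfrak o)$, with $\lambda\in X_*(T)^{\sigma^f}$ as in §4. Such a $g$ is in $G^+$ exactly when $\lambda\in P_K$, and in $G^{++}$ exactly when $\lambda\in P_K^\circ$. So $G^{++}=G^+\lambda_0(\pi)$ and $Z_K^\circ=t^{b_K}Z_K$. Apply Theorem A. ∎

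**Remark.** Reductivity is needed in part 4. Consider the group of matrices
$$x^2\begin{pmatrix}1&b\\0&1\end{pmatrix}\oplus y\begin{pmatrix}1&b\\0&1\end{pmatrix}\oplus(x).$$
Here $P_K=\mathbb N_0^2$ is Gorenstein. But $Z_K=1+t^2+\cdots$ and $Z_K^\circ=t^7+qt^9+\cdots$, so Theorem A rules out a functional equation.

## 6. Proof of Theorem C

Let $G=\operatorname{Aut}\mathcal L$ act on row vectors. Gradings of $\mathcal L\otimes K$ are the same as $K$-cocharacters $\lambda$ with only positive weights, and the weight of the grading is $|\lambda|$. Since a grading exists, these are the interior cocharacters, and $e=0$. So $b_K=\operatorname{wt}(\mathcal L\otimes K)$, and **part 2** is Theorem B(1).

**Part 1.** Let $\lambda$ be the natural grading. For almost all $K$, the lattice $\mathfrak o^n$ is a graded Lie ring generated by its degree-one part $L_1$. So $g\in G^+$ exactly when $L_1g\subseteq\mathfrak o^n$, and $g\in G^{++}$ exactly when $L_1g\subseteq\pi\mathfrak o^n$. Since $\lambda(\pi)$ acts on $L_1$ as $\pi$, we get $G^{++}=\lambda(\pi)G^+$.

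Left translation by $\lambda(\pi)$ multiplies $\mu$ by $|\det\operatorname{Ad}\lambda(\pi)|$. This equals $q^\delta$, because $\operatorname{Ad}\lambda(\pi)$ acts on $\operatorname{Der}_i$ as $\pi^{-i}$. Hence $Z_K^\circ=q^\delta t^bZ_K$, and Theorem A applies.

As a check, take the groups $\Gamma_{t^m}$, $m\ge2$, of [BKO]. Their description of $G$ gives split rank $3$ and $u=7m-1$, and we have $\delta=4m$. Our factor is $-p^{11m-1-(2m+4)s}$. For $m=2,3$ it agrees with the factors $-p^{21-8s}$ and $-p^{32-10s}$ computed there.

**Part 3.** In either sense of functional equation, $b=b_{\mathbb Q_p}$ for almost all $p$. In the first sense this was shown in proving B(3). In the second it follows from B(1), since $-b$ is the degree of $W_i$ in $Y$.

Let $T$ be a maximal $\mathbb Q$-torus of $G$. Let $P$ and $P^\circ$ be its nonnegative and interior cocharacters over $\bar{\mathbb Q}$, with generating series $h$ and $h^\circ$. Infinitely many primes split $T$, and for these $P_{\mathbb Q_p}=P$. We claim that $P$ is Gorenstein. In the first sense this is B(3).

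In the second sense, one function $W$ serves infinitely many split primes. Its coefficients as a series in $Y$ are rational functions of $X$ with integer values at infinitely many integers, so they are polynomials. Proposition 3(2) then gives $W(1,Y)=h(Y)$, whence $h(Y^{-1})=\pm Y^bh(Y)$.

The set $P^\circ$ consists of the lattice points in the relative interior of the pointed cone spanned by $P$. So Stanley's reciprocity theorem [St, Theorem 4.6.14] gives $h(Y^{-1})=\pm h^\circ(Y)$. Thus $h^\circ=Y^bh$, and $P$ is Gorenstein as in B(3).

Consequently $P^\circ$ has a unique element of least weight. It is Galois invariant, so it defines a grading over $\mathbb Q$ that is minimal over every extension field. Hence $b_{\mathbb Q_p}=\operatorname{wt}(\mathcal L)$.

**Part 4.** Let $\mathcal L$ have basis $x,y,z,w,x',x'',y',z',c$, with nonzero brackets
$$[x,w]=x',\quad[x,x']=x'',\quad[y,w]=y',\quad[z,w]=z',\quad[x,x'']=[y,y']=[z,z']=c.$$
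The operators $\operatorname{ad}x,\operatorname{ad}y,\operatorname{ad}z$ commute on the abelian span of the last six vectors. So $\mathcal L$ is a nilpotent Lie algebra.

Let $A$ be the split torus of automorphisms scaling $x,y,z,w$ by $a^2,a^3,a^3,b$. The spaces $\langle x\rangle$, $\langle y,z\rangle$ and $\langle w\rangle$ are full weight spaces of $A$. So an automorphism centralising $A$ is given by a triple $(\alpha,\gamma,\beta)\in\mathbb G_m\times\mathrm{GL}_2\times\mathbb G_m$ acting on them. A triple extends to an automorphism exactly when $\gamma\gamma^{\mathsf T}=\alpha^3I_2$.

The identity component of the centraliser is therefore a $3$-dimensional torus $T$. It contains every torus containing $A$, so it is maximal.

With $i=\sqrt{-1}$, a cocharacter of $T$ has weights $(m,m_+,m_-,m')$ on $x$, $y+iz$, $y-iz$, $w$, subject only to $m_++m_-=3m$. It is a grading exactly when these four integers are positive, and its weight is then $13m+6m'$.

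- If $p\equiv1\pmod4$, then $T$ splits over $\mathbb Q_p$. The minimum is $19$, attained at $(1,1,2,1)$ and $(1,2,1,1)$.
- Over $\mathbb Q$, and over $\mathbb Q_p$ with $p\equiv3\pmod4$, rationality forces $m_+=m_-$. So $A$ is a maximal split torus. The minimum is $32$, attained at $(2,3,3,1)$.

Part 2 gives the stated degrees. The lattice spanned by the basis carries the grading of weight $32$, so it satisfies the hypothesis of the conjecture in [BKO]. ∎

By B(3), this group of Hirsch length $9$ has no functional equation at almost all $p\equiv1\pmod 4$.

## 7. Proof of Theorem D

### Part 1

After a Veronese embedding, $X\subseteq\mathbb P^{m-1}$ is cut out by quadratic forms $Q=(Q_1,\dots,Q_l)$ with integral coefficients. Define the $m\times l$ matrix $D(x)$ by $yD(x)=Q(x+y)-Q(x)-Q(y)$. Put $n=1+m+l$ and
$$\nu(x)=\begin{pmatrix}1&x&Q(x)\\0&I_m&D(x)\\0&0&I_l\end{pmatrix}.$$
Then $\nu(x)\nu(y)=\nu(x+y)$. Let $G=\{a\nu(x)\}\cong\mathbb G_m\times\mathbb G_a^m$.

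The coefficient of $t^n$ counts the classes $x\in K^m/\mathfrak o^m$ for which $\pi\nu(x)$ is integral. This means that $y=\pi x$ is integral and $Q(y)\equiv0\bmod\pi$. So the coefficient is the number of $\mathbb F_q$-points of the affine cone over $X$. ∎

### Part 2

**The Lie ring.** Let $C=\langle c_1,c_2,c_3\rangle_{\mathbb Z}$, and put
$$V_1=\langle z_1,z_2\rangle,\qquad V_2=\langle x_1,x_2,x_3,y_1,y_2,y_3\rangle=\mathbb Z^3\otimes\mathbb Z^2,\qquad V_3=\operatorname{Hom}(V_1,C).$$
Let $V=V_1\oplus V_2\oplus V_3$ and $L=V\oplus C$. The nonzero brackets are $[z,w]=w(z)$ for $z\in V_1$, $w\in V_3$, and
$$([x_i,y_j])_{i,j}=\Sigma=\begin{pmatrix}c_3&c_1&c_2\\c_1&c_3&0\\c_2&0&c_1\end{pmatrix}.$$
Then $L$ has class $2$ and rank $17$. Let $\Gamma$ have Lie algebra $L\otimes\mathbb Q$.

For $\ell\in C^*$, let $\Sigma_\ell$ be the result of applying $\ell$ to the entries of $\Sigma$. The cubic $\det\Sigma=c_1c_3^2-c_1^3-c_2^2c_3$ defines $E\subset\mathbb P(C^*)$. This curve is smooth outside characteristic $2$, so $\Sigma_\ell$ has rank $2$ on $E$ and rank $3$ off it.

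**The automorphisms.** Work in characteristic zero, and write maps on the left. For $\ell\ne0$, the radical of the form $\ell\circ[\ ,\ ]$ on $V$ is $\operatorname{Hom}(V_1,\ker\ell)$ if $\ell\notin E$. Its dimension is larger by $2$ if $\ell\in E$.

So automorphisms preserve the plane cubic $E$, whose projective automorphism group is finite. The subgroup $G'$ acting on $C$ by scalars therefore has finite index. By (T2), applied to the identity component, it suffices to count the lattices $\gamma(L_p)\subseteq L_p=L\otimes\mathbb Z_p$ with $\gamma\in G'(\mathbb Q_p)$.

The radicals for $\ell\notin E$ span $V_3$, whose centraliser in $V$ is $V_2\oplus V_3$. So automorphisms preserve these two subspaces of $V=L/C$.

Suppose $\gamma$ acts on $C$ by the scalar $a$. The map it induces on $V_2$ multiplies all the forms $\ell\circ[\ ,\ ]$ by $a$. For a fixed $\ell_0\notin E$, it therefore commutes with all $\Sigma_{\ell_0}^{-1}\Sigma_\ell\otimes1$. The matrices $\Sigma_{\ell_0}^{-1}\Sigma_\ell$ act absolutely irreducibly, since $\det\Sigma$ is absolutely irreducible. By Schur's lemma the map is $1\otimes h$ with $h\in\mathrm{GL}_2$, and $a=\det h$. We write $h$ for $1\otimes h$.

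Thus $\gamma$ acts on $V$ by
$$z\mapsto gz+\phi z+\psi z,\qquad x\mapsto hx+\kappa x,\qquad w\mapsto a\,w\circ g^{-1},$$
for $z\in V_1$, $x\in V_2$, $w\in V_3$. Here $g\in\mathrm{GL}_2$, $\phi:V_1\to V_2$, $\psi:V_1\to V_3$ and $\kappa:V_2\to V_3$. Such a map respects the bracket exactly when
$$(\kappa x)(gz)=-[\phi z,hx],\qquad(\psi z_1)(gz_2)-(\psi z_2)(gz_1)=[\phi z_1,\phi z_2].\tag{5}$$
The component $V\to C$ of $\gamma$ is arbitrary.

**The count.** Let the elementary divisors of $g$ and $h$ have exponents $i_1\le i_2$ and $j_1\le j_2$. Put $\alpha=v(a)=j_1+j_2$. Integrality requires $i_1,j_1\ge0$ and $i_2\le\alpha$. We have
$$v(\det\gamma)=12\alpha-2(i_1+i_2),$$
which lies between $8\alpha$ and $12\alpha$. So index $p^{20}$ means $\alpha=2$ and $i_1+i_2=2$.

Each lattice $\Lambda\subseteq V\otimes\mathbb Z_p$ that occurs as a projection has $|\operatorname{Hom}(\Lambda,C/p^2C)|=p^{84}$ lifts, and all of them occur. It remains to count the lattices $\Lambda$.

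The lattice $\Lambda$ determines $g\mathbb Z_p^2$ and $h\mathbb Z_p^2$. There is one sublattice of $\mathbb Z_p^2$ of type $(1,1)$, and there are $p^2+p$ of type $(0,2)$. Using $\mathrm{GL}_2(\mathbb Z_p)^2$, we may fix $g=\operatorname{diag}(p^{i_1},p^{i_2})$ and $h=\operatorname{diag}(p^{j_1},p^{j_2})$. We then count integral solutions of (5), modulo right composition with integral solutions $(\phi',\psi',\kappa')$ for $g=h=1$.

Such a composition changes $\phi$ to $\phi+h\phi'$, and every integral $\phi'$ occurs. Write $\phi z_r=\xi_r+\eta_r$ for $r=1,2$, with $\xi_r$ in the span of the $x_i$ and $\eta_r$ in the span of the $y_i$. Then $\xi_r$ matters modulo $p^{j_1}$ and $\eta_r$ modulo $p^{j_2}$. The coefficient of $c_1$ in $\Sigma$ is unimodular. So (5) can be solved with $\kappa$ and $\psi$ integral exactly when
$$p^{j_2}\xi_r\equiv p^{j_1}\eta_r\equiv0\pmod{p^{i_r}}\quad(r=1,2),\qquad[\phi z_1,\phi z_2]\equiv0\pmod{p^{i_1}}.\tag{6}$$

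Fix such a $\phi$. It determines $\kappa$. Put $\psi_{rs}=(\psi z_r)(z_s)$. The entries $\psi_{11},\psi_{12},\psi_{22}\in C\otimes\mathbb Z_p$ are free, and they determine $\psi_{21}$. Compositions with $\phi'=0$ add $p^{2-i_s}\psi'_{rs}$ to $\psi_{rs}$, where $\psi'$ is any symmetric integral array. So there are $p^{3(2-i_1)+6(2-i_2)}$ classes of $\psi$.

Let $N_p$ be the number of commuting pairs in $V_2\otimes\mathbb F_p$. From (6) we obtain:

| $(i_1,i_2)$ | $(j_1,j_2)$ | choices of $g\mathbb Z_p^2,\ h\mathbb Z_p^2$ | classes of $\phi$ | classes of $\psi$ |
|---|---|---|---|---|
| $(1,1)$ | $(1,1)$ | $1$ | $N_p$ | $p^9$ |
| $(1,1)$ | $(0,2)$ | $p^2+p$ | $p^6$ | $p^9$ |
| $(0,2)$ | $(1,1)$ | $p^2+p$ | $p^6$ | $p^6$ |
| $(0,2)$ | $(0,2)$ | $(p^2+p)^2$ | $p^6$ | $p^6$ |

By orthogonality of additive characters,
$$N_p=p^{-3}\sum_{\ell\in\mathbb F_p^3}p^{12-2\operatorname{rank}\Sigma_\ell}=p^9+p^6-p^3+p^3(p-1)(p^2-1)|E(\mathbb F_p)|.$$
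Multiplying the three counts in each row, adding the rows, and multiplying by $p^{84}$ gives the stated formula.

**Non-uniformity.** Suppose $\zeta^\wedge_\Gamma$ were finitely uniform. Then $\tau_p=p+1-|E(\mathbb F_p)|$ would be given, for almost all $p$, by finitely many rational functions of $p$. Since $|\tau_p|\le2\sqrt p$, it would be bounded.

But $E$ has complex multiplication by $\mathbb Z[i]$, so $4p-\tau_p^2$ is a square for every $p\equiv1\pmod4$. There would then be only $O(\sqrt N)$ such primes up to $N$, which is false. ∎

The same argument shows that the split connected group of part 1, with $k=\mathbb Q$ and $X=E$, is not finitely uniform.
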